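# Pacing Multipliers in Randomized Mechanisms: A Roberts Theorem for Lotteries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Roberts's theorem describes the deterministic truthful mechanisms for unrestricted valuations. Its counterpart for mechanisms that are truthful in expectation has remained open. We consider *pacing lotteries*, which draw a random multiplier for each agent and run VCG on the scaled bids. We prove that with more alternatives than agents, every truthful and unanimous mechanism is a pacing lottery, up to the splitting of ties. No regularity is assumed. The threshold is exact, since the statement fails whenever the number of alternatives is at most the number of agents. With at least three alternatives we still characterize all truthful unanimous mechanisms, by allowing the law of the multipliers to be signed. Finally, with more alternatives than agents, we show that such a mechanism can balance its budget only by ignoring some agent with probability one.

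## 1. Introduction

A platform choosing among alternatives often multiplies each participant's bids by a personal factor and selects the alternative with the largest scaled total. With suitable payments, this is truthful. Roberts (1979) proved that when valuations are unrestricted and at least three alternatives can be chosen, a deterministic truthful mechanism can do nothing else, apart from adding a constant to each alternative.

Randomization enlarges the options. Suppose that two agents value three alternatives at $(3,2,0)$ and $(0,2,3)$. The platform can draw $t\in[0,1]$ and use the multipliers $(t,1-t)$. It then selects the compromise when $1/3<t<2/3$. However, truthfulness in expectation does not require a mechanism to be built in this way. It only requires that each agent receive her favorite among a menu of priced lotteries. Whether Roberts's theorem has an analogue for such mechanisms is a basic question, and to our knowledge it has not been answered.

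We answer it for *unanimous* mechanisms, those that select an alternative whenever every agent strictly prefers it to all others. This is the hypothesis of the random dictatorship theorem for mechanisms without money. For deterministic mechanisms, it removes the constants from Roberts's formula.

Similar multipliers appear in the work of Conitzer et al. (2022) on auction markets with budgets. They describe an outcome by one *pacing multiplier* per buyer together with a fractional split of ties, and they show that a buyer gains nothing from richer bids. They handle ties by smoothing the allocation. A similar description holds on the designer's side. With $n$ agents and $m>n$ alternatives, we show that the designer has nothing richer available either: a truthful unanimous mechanism is a fixed law of pacing multipliers together with a split of ties.

The proof recovers the multipliers from the ties. We add a common boost to each alternative and record how the outcome changes with the boosts. Truthfulness forces the moments of this record to be polynomials in the bids, and their coefficients are the moments of a possibly signed law of multipliers.

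The example above explains the threshold. An alternative wins on a region of multipliers cut out by $m-1$ inequalities. If $m>n$, this region can be a tiny simplex, so the law must be nonnegative. If $m\le n$, negative mass can be hidden, and we construct a truthful mechanism that hides it.

**Presentation of results.** Section 2 reviews related work and Section 3 defines the model. Section 4 proves the characterization and shows that its threshold is exact. Section 5 treats budget balance, and Section 6 concludes. Two technical proofs are in the e-companion.

## 2. Related work

The closest results concern deterministic mechanisms. Lavi et al. (2009) give simpler proofs of Roberts's theorem. Mishra and Sen (2012) show that neutral mechanisms maximize weighted welfare, even when values lie in an interval. These results also describe lotteries over deterministic truthful mechanisms, but they do not apply to mechanisms that are only truthful in expectation.

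Without money, Gibbard (1977) and Hylland (1980) show that strategyproof unanimous lotteries are random dictatorships. These are the pacing lotteries in which a single multiplier is nonzero. With money, Mehta and Vazirani (2004) decompose truthful auctions of digital goods into deterministic ones, using the fact that each type is one number. With multidimensional types, Dobzinski and Dughmi (2009) show that truthfulness in expectation can be strictly more powerful under communication constraints. Lower bounds such as those of Dughmi and Vondrák (2011) proceed without a characterization.

Recently, Anastasiadis et al. (2026), Li (2026), and Wang et al. (2026) proved a lower bound of $(n+1)/2$ for truthful-in-expectation scheduling. They study approximation ratios for additive costs, whereas we describe the mechanisms themselves on the unrestricted domain.

Several of our tools are classical. The symmetry of cross derivatives is the integrability condition of multidimensional mechanism design (Rochet 1987, Jehiel et al. 1999). Combined across agents, it gives the equation of John (1938). Our polynomial moments are an instance of the moment conditions for Radon transforms (Helgason 2011). Recovering a law from mixed derivatives of choice probabilities comes from random utility theory (McFadden 1981).

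## 3. Pacing Lotteries for Social Choice

There is a set $N$ of $n\ge2$ agents and a set $A$ of $m\ge 2$ alternatives. A *profile* is any matrix $v\in\mathbb R^{N\times A}$. Its row $v_i$ is the valuation of agent $i$, and $v^a$ denotes its column for alternative $a$. For a *boost* $u\in\mathbb R^A$, the profile $v+u$ has entries $v_{ia}+u_a$. We write $e_a$ for unit vectors, $\|\cdot\|$ for the maximum norm, and $\Delta(T)$ for the lotteries over $T$.

**Definition 1.** A *rule* is a map $x$ from profiles to $\Delta(A)$. It is *truthful* if there are expected payments $p_i$ such that, for all $i$, $v$ and $v_i'$,
$$v_i\cdot x(v)-p_i(v)\ \ge\ v_i\cdot x(v_i',v_{-i})-p_i(v_i',v_{-i}).$$
It is *unanimous* if $x_a(v)=1$ whenever $v_{ia}>v_{ib}$ for all $i$ and all $b\ne a$.

Let $H=\{\alpha\in\mathbb R^N:\sum_i\alpha_i=1\}$, and let $\Lambda$ be the simplex of nonnegative vectors in $H$. The vector $\alpha v\in\mathbb R^A$ lists the *paced welfare* $\sum_i\alpha_iv_{ia}$ of each alternative.

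**Definition 2 (Pacing lottery).** Let $\mu$ be a probability measure on $\Lambda$. The *pacing lottery* $x^\mu$ draws $\alpha$ from $\mu$ and selects the first maximizer $a$ of $\alpha v$ in a fixed order. An agent with $\alpha_i=0$ pays nothing. Any other agent pays
$$p_i^\alpha(v)=\frac1{\alpha_i}\Big(\max_{c}\sum_{k\ne i}\alpha_kv_{kc}-\sum_{k\ne i}\alpha_kv_{ka}\Big).$$

For each $\alpha$ this is weighted VCG, and $0\le p_i^\alpha(v)\le 2\|v_i\|$. Hence every pacing lottery is truthful and unanimous.

We will also need signed laws. By a *generalized function* we mean a Schwartz distribution, and $\langle\mu,f\rangle$ denotes its value on a smooth function $f$. Since indicators are not smooth, we average over a random boost.

**Definition 3 (Signed law).** A *signed law* is a generalized function $\mu$ on $H$, supported in $\Lambda$, with $\langle\mu,1\rangle=1$. It *represents* $x$ if, for every $v$, every $a$ and every Schwartz function $\psi$ on $\mathbb R^A$,
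$$\int x_a(v+u)\psi(u)\,du=\Big\langle\mu,\ \alpha\mapsto\int \mathbf 1[a\text{ maximizes }\alpha v+u]\,\psi(u)\,du\Big\rangle. \tag{1}$$
Let $\sigma_a(z)=e^{z_a}/\sum_be^{z_b}$. The law is *admissible* if, for all $v$, $i$, $a$ and $h\in\mathbb R^A$,
$$\langle\mu,\sigma_a(\alpha v)\rangle\ge0
\quad\text{and}\quad
\sum_{b,c}(h_b-h_c)^2\,\langle\mu,\alpha_i\sigma_b(\alpha v)\sigma_c(\alpha v)\rangle\ge0. \tag{2}$$

Every probability measure on $\Lambda$ is admissible and represents its pacing lottery. Two rules represented by the same law agree almost everywhere.

### Discussion on the model setup

We do not assume that rules are continuous or even measurable. Unanimity does matter. For instance, the rule $\sigma(\sum_iv_i)$ is truthful but is not a pacing lottery. We do not characterize rules that violate unanimity.

## 4. Characterization

We state the two characterizations first. We then construct the law, prove that it is nonnegative when $m>n$, and examine the case $m\le n$.

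**Theorem 1.** *Let $m>n$, and let $x$ be truthful and unanimous. There is a unique probability measure $\mu$ on $\Lambda$ such that, at every profile $v$,*
$$x(v)\in\sum_{\emptyset\ne T\subseteq A}\mu\{\alpha:\arg\max\alpha v=T\}\cdot\Delta(T). \tag{3}$$
*In particular, $x(v)=x^\mu(v)$ whenever ties have $\mu$-probability zero, which holds for almost every $v$.*

**Theorem 2.** *Let $m\ge3$ and $n\ge 2$. Every truthful unanimous rule is represented by a unique signed law, and this law is admissible. Conversely, every admissible signed law represents a truthful unanimous rule.*

### 4.1. Existence of a Law

Fix a truthful unanimous rule $x$. We first show that truthfulness provides the regularity we need.

**Lemma 1.**

(a) *If $s>0$ and $v_i'=v_i+sh_i$ for all $i$, then for every $h\in\mathbb R^A$,*
$$(x(v')-x(v))\cdot h\ge-2\sum_i\|h_i-h\|.$$

(b) *For every $v$ and $a$, the function $x_a$ is continuous at the profile $v+se_a$ for all but countably many $s$.*

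(c) *If $x_a=0$ almost everywhere on an open set, then $x_a=0$ throughout that set.*

*Proof.* (a) Change one agent's report at a time. Adding her two incentive constraints shows that the change $\delta_i$ in the lottery satisfies $\delta_i\cdot h_i\ge0$. Since $\|\delta_i\|_1\le2$, summing over $i$ gives the claim.

(b) By (a), the function $s\mapsto x_a(v+se_a)$ is nondecreasing. Also by (a), for every $s>0$,
$$x_a(v-se_a)\le\liminf_{v'\to v}x_a(v')\le\limsup_{v'\to v}x_a(v')\le x_a(v+se_a).$$
So $x_a$ is continuous wherever its restriction to this line is.

(c) The function $x_a$ vanishes at its continuity points in the set. Now use $x_a(v)\le x_a(v+se_a)$ for a suitable small $s>0$. ∎

Discontinuity sets are Borel. By (b) and Fubini's theorem, $x$ is therefore continuous almost everywhere, and hence measurable. Likewise, for each fixed $v$, it is continuous at $v+u$ for almost every boost $u$. This remains true if one coordinate of $u$ is fixed at zero, because the probabilities sum to one. In either case, dominated convergence shows that $\int x(v+u)\psi(u)\,du$ is continuous in $v$.

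Write $\partial_{ia}=\partial/\partial v_{ia}$, and let $D_a=\sum_i\partial_{ia}$ be the derivative along a boost.

**Lemma 2.** *As generalized functions, for all $i,a,b,c$,*
$$\partial_{ia}x_b=\partial_{ib}x_a,\qquad \sum_a\partial_{ia}x_c=0,\qquad \partial_{ia}D_bx_c=\partial_{ib}D_ax_c. \tag{4}$$

*Proof.* Agent $i$'s utility is convex in $v_i$ and has subgradient $x(v)$. This gives the first identity. Summing it over $a$ gives the second. Three applications of the first give
$$\partial_{ia}\partial_{kb}x_c=\partial_{ia}\partial_{kc}x_b=\partial_{kc}\partial_{ib}x_a=\partial_{ib}\partial_{ka}x_c,$$
and we sum over $k$. ∎

Fix an alternative $o$ and let $A'=A\setminus\{o\}$. For a profile $v$, define $V\in\mathbb R^{N\times A'}$ by $V_{ib}=v_{ib}-v_{io}$. Until the last step of this subsection, boosts lie in $\mathbb R^{A'}$, with $u_o=0$. The next lemma is proved in Section EC.1.

**Lemma 3.** *There is a constant $S$, depending only on $m$, with the following properties. If $\|u\|>S\|V\|$, then some alternative has probability zero throughout a neighborhood of $v+u$. If $\max_bu_b>S\|V\|$, then $x_o(v+u)=0$.*

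We use two published theorems.

- *Paley–Wiener–Schwartz* (Hörmander 1990, Theorem 7.3.1). If $\varphi$ is entire on $\mathbb C^n$ and $|\varphi(w)|\le C(1+\|w\|)^ke^{C\|\operatorname{Re}w\|}$, then $\varphi(w)=\langle\mu,e^{-\alpha\cdot w}\rangle$ for a compactly supported generalized function $\mu$.
- *Support theorem* (Helgason 2011, Chapter I). Let $n\ge2$, let $f\in C_c^\infty(\mathbb R^n)$, and let $K$ be compact and convex. If $f$ integrates to zero over every hyperplane that misses $K$, then $f$ vanishes outside $K$.

*Proof of existence and uniqueness in Theorem 2.* We proceed through five claims.

**The ties have bounded support.** Let $X_a(u)=x_a(v+u)$. By continuity in $v$ and (4), two facts hold at every $v$. The generalized function $X_a$ depends only on $V$, and $\partial_{u_b}X_a=\partial_{u_a}X_b$ for $a,b\in A'$. Define
$$\nu_V=(-1)^{m-1}\Big(\prod_{b\in A'}\partial_{u_b}\Big)X_o .$$
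We have $\partial_{u_b}X_o=-\sum_{a\in A'}\partial_{u_a}X_b$ for $b\in A'$. Thus $\nu_V$ vanishes on any open set where some $X_a$, with $a\in A$, vanishes. By Lemma 3, it is supported in $\{\|u\|\le S\|V\|\}$.

Take any $R>0$ with $R\ge S\|V\|$. Multiplying $f$ by a smooth cutoff at scale $R$, integrating by parts, and using $0\le X_o\le1$, we obtain
$$|\langle\nu_V,f\rangle|\le C\max_{|\gamma|\le m-1}R^{|\gamma|}\sup_{\|u\|\le2R}|\partial^\gamma f(u)|. \tag{5}$$

We can also recover $X_o$ from $\nu_V$. For $\psi\in C_c^\infty(\mathbb R^{A'})$, let $\Psi(u')=\int_{u\le u'}\psi(u)\,du$. The support of $\Psi$ is bounded below in every coordinate. By Lemma 3, the support of $X_o$ is bounded above in every coordinate. Integration by parts therefore gives
$$\int X_o\psi=\langle\nu_V,\Psi\rangle. \tag{6}$$

**The moments are polynomials in the bids.** For $\eta\in\mathbb R^{A'}$ and $d\ge0$, let
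$$M_d(V,\eta)=\langle\nu_V,(\eta\cdot u)^d\rangle.$$
This is continuous in $V$ and is a homogeneous polynomial of degree $d$ in $\eta$. The third identity in (4) gives $\partial_{ia}\partial_{u_b}\nu=\partial_{ib}\partial_{u_a}\nu$. Pairing with $(\eta\cdot u)^{d+1}$ yields
$$\eta_b\,\partial_{ia}M_d=\eta_a\,\partial_{ib}M_d\qquad(a,b\in A'). \tag{7}$$

Here we use $m\ge3$. Since we can take $b\ne a$, the polynomial $\partial_{ia}M_d$ is divisible by $\eta_a$. The quotient $Q_i$ does not depend on $a$, has degree $d-1$ in $\eta$, and again satisfies (7). Iterating,
$$\partial_{i_1a_1}\cdots\partial_{i_ka_k}M_d=\eta_{a_1}\cdots\eta_{a_k}\,Q_{i_1\dots i_k},$$
where $Q_{i_1\dots i_k}$ has degree $d-k$ in $\eta$ and vanishes when $k=d+1$.

So $M_d$ is a polynomial in $V$ of degree at most $d$. For $k=d$ the quotients are constants. Hence the part of degree $d$ equals $P_d(V\eta)$, for a homogeneous polynomial $P_d$ on $\mathbb R^N$. By (5), $|M_d|=O(\|V\|^d)$ as $V\to0$, so the lower-degree parts vanish. Therefore
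$$M_d(V,\eta)=P_d(V\eta).$$

**One law generates all the moments.** Let $\varphi=\sum_dP_d/d!$. Then $\langle\nu_V,e^{\eta\cdot u}\rangle=\varphi(V\eta)$, also for complex $\eta$.

Since $|A'|\ge2$, every $w\in\mathbb C^N$ can be written as $V\eta$ with
$$\|V\|\le1,\qquad \eta=(\|\operatorname{Re}w\|,\ \sqrt{-1}\,\|\operatorname{Im}w\|,\ 0,\dots,0).$$
By (5), the series for $\varphi$ converges uniformly on bounded sets, and
$$|\varphi(w)|\le C(1+\|w\|)^{m-1}e^{2S\|\operatorname{Re}w\|}.$$
Hence $\varphi(w)=\langle\mu,e^{-\alpha\cdot w}\rangle$ for a compactly supported $\mu$ on $\mathbb R^N$. Comparing transforms, $\nu_V$ is the image of $\mu$ under $\alpha\mapsto-\alpha V$. Equation (6) becomes
$$\int x_o(v+u)\psi(u)\,du=\langle\mu,\Psi(-\alpha V)\rangle. \tag{8}$$

**The law lives on the simplex.** Adding a boost to $v$ translates $\nu_V$, so $\varphi(w+s\mathbf 1)=e^{-s}\varphi(w)$. Differentiating at $s=0$ gives $(\sum_i\alpha_i-1)\mu=0$. Thus $\mu$ is a generalized function on $H$.

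Fix $w\in\mathbb R^N$ and $b\in A'$. Take $V^b=w$ and let the other columns of $V$ be zero. Let $f\in C_c^\infty(\mathbb R)$ be supported in $(-\min_iw_i,\infty)$. Let $\psi$ be $f'(u_b)$ times unit-mass bumps on the negative half-line in the other coordinates. On the support of $\psi$, every agent strictly prefers $b$ to all other alternatives. So (8) gives $\langle\mu,f(-\alpha\cdot w)\rangle=0$.

Applying this to $w$ and $-w$, the image of $\mu$ under $\alpha\mapsto\alpha\cdot w$ is supported in $[\min_iw_i,\max_iw_i]$. This interval is the image of $\Lambda$. Now convolve $\mu$ with a bump of radius $\varepsilon$ and apply the support theorem to the $\varepsilon$-neighborhood of $\Lambda$. Letting $\varepsilon\to0$ shows that $\mu$ is supported in $\Lambda$.

**The law represents the rule.** Now let boosts range over $\mathbb R^A$. Applying (8) to $v+se_o$ and integrating over $s$ gives (1) for $a=o$ and compactly supported $\psi$.

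Let $\bar X_a$ be the generalized function of $u$ defined by the right side of (1). The vector $\bar X$ is a gradient, because the indicators in (1) form the gradient of $\max_a(\alpha v+u)_a$. So for $b\neq o$,
$$\partial_{u_o}(X_b-\bar X_b)=\partial_{u_b}(X_o-\bar X_o)=0.$$
Both $X_b$ and $\bar X_b$ vanish when $u_o$ exceeds all other coordinates by enough. Hence $X_b=\bar X_b$.

Density extends (1) to Schwartz functions, and summing (1) over $a$ gives $\langle\mu,1\rangle=1$. Finally, any signed law satisfying (1) has images $\nu_V$. Its transform is then $\varphi$, so it equals $\mu$. ∎

The statements about admissibility in Theorem 2 are proved in Section EC.2.

### 4.2. Positivity and Ties

*Proof of Theorem 1.* Since $m>n\ge2$, the rule is represented by a signed law $\mu$. Choose distinct $b_1,\dots,b_n\in A'$. Set $V^{b_i}=-e_i$ and let the other columns be zero. In (8), use unit-mass bumps on the negative half-line in the remaining coordinates. Since $x_o\ge0$,
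$$\Big\langle\mu,\ \alpha\mapsto\int_{u\le\alpha}\psi(u)\,du\Big\rangle\ge0\qquad\text{for all nonnegative }\psi\in C_c^\infty(\mathbb R^n).$$

Let $g\in C_c^\infty(\mathbb R^n)$ be nonnegative, and let $\theta$ be a nonzero, nonnegative bump supported in $(1,2)$. For $t>0$, take
$$\psi(u)=t^{-n}g(u)\,\theta\Big(\frac{1-\sum_iu_i}{t}\Big).$$
For $\alpha\in H$, the substitution $u=\alpha-ts$ turns the inner integral into
$$\int_{s\in\mathbb R^n_+}g(\alpha-ts)\,\theta\Big(\sum_is_i\Big)\,ds.$$
As $t\to0$, this converges with all its derivatives to a positive constant times $g(\alpha)$. Hence $\langle\mu,g\rangle\ge0$, and $\mu$ is a probability measure.

Now fix $v$. By (1), $x(v+u)=x^\mu(v+u)$ for almost every $u$. Given $h\in\mathbb R^A$, choose such boosts $u^k=s_kh^k$ with $s_k\downarrow0$ and $h^k\to h$. Lemma 1(a) gives
$$x(v)\cdot h\le x^\mu(v+u^k)\cdot h+2n\|h^k-h\|.$$
For each $\alpha$ and all large $k$, the winner at $v+u^k$ maximizes $\alpha v$. By Fatou's lemma,
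$$x(v)\cdot h\le\int\max\{h_a:a\in\arg\max\alpha v\}\,d\mu(\alpha).$$
The right side is the support function of the compact convex set in (3). This proves (3). Any measure satisfying (3) represents $x$, so $\mu$ is unique. ∎

### 4.3. Few Alternatives

The bound $m>n$ cannot be relaxed for any number of agents.

**Theorem 3.** *If $2\le m\le n$, some truthful unanimous rule differs from every pacing lottery on a set of profiles of positive measure.*

*Proof.* If $A=\{a,b\}$, select $a$ exactly when $\sum_i(e^{v_{ia}-v_{ib}}-1)>0$. This rule is unanimous, and it is truthful because it is monotone in each difference. On an open set of profiles, its outcome changes when all values are scaled down by a common factor. That never happens in a pacing lottery.

Let $m\ge3$. Consider the Euclidean balls in $H$ of radii $R=1/(2n)$ and $R/7$ around the barycenter of $\Lambda$. Call the small ball the *core*, and call the rest of the large ball the *shell*. Let $\mu$ have density proportional to $+1$ on the shell and $-1$ on the core. By Theorem 2, it suffices to show that $\mu$ is admissible, since uniqueness then excludes every probability measure.

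Fix $v$ and $a\ne b$. We claim that some unit vector $\xi$ with $\sum_i\xi_i=0$ satisfies
$$\xi\cdot(v^b-v^a)=0\quad\text{and}\quad\xi\cdot(v^c-v^a)\le0\ \text{ for all }c.$$
Indeed, $\xi\mapsto(\xi\cdot(v^c-v^a))_{c\ne a}$ maps a space of dimension $n-1$ to one of dimension $m-1\le n-1$. If it has a nonzero kernel, take $\xi$ there. Otherwise it is bijective, and we normalize the preimage of the nonzero vector with entry $0$ at $b$ and $-1$ elsewhere.

As $\alpha$ moves in direction $\xi$, the quantity $\sigma_a(\alpha v)$ does not decrease and the ratio $\sigma_b/\sigma_a$ is constant. The translates of the core by $2R\xi/7$, $4R\xi/7$ and $6R\xi/7$ have disjoint interiors and lie in the shell. Hence
$$\int_{\text{shell}}G\ \ge\ 3\int_{\text{core}}G\qquad\text{for }G\in\{1,\ \sigma_a,\ \sigma_a\sigma_b\}.$$
The case $G=1$ shows that $\mu$ can be normalized, and the case $G=\sigma_a$ gives the first part of (2). On the large ball we have $1/(2n)\le\alpha_i\le3/(2n)$. So $\langle\mu,\alpha_i\sigma_a\sigma_b\rangle\ge0$, which gives the second part. ∎

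For $m\ge3$, Roberts's theorem implies that deterministic truthful unanimous rules maximize a fixed paced welfare. When $3\le m\le n$, the rule above is therefore not a lottery over such rules.

## 5. Relationship to Budget Balance

Green and Laffont (1979) show that efficient truthful mechanisms cannot generally make payments sum to zero. For deterministic mechanisms, Nath and Sandholm (2016) show that balance requires a *sink*, an agent whose report is ignored. One might hope that randomization lets the imbalances cancel in expectation. For unanimous rules with $m>n$, it does not.

**Theorem 4.** *Let $m>n$. Suppose a unanimous rule is truthful with payments satisfying $\sum_ip_i(v)=0$ for all $v$. Then, under its law $\mu$, some multiplier is zero with probability one. Conversely, every such $\mu$ is the law of a budget-balanced truthful mechanism.*

*Proof.* For the converse, run the pacing lottery and give all the revenue to the first agent whose multiplier is zero. Her report affects neither the outcome nor the revenue.

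For the first statement, fix $b\ne o$. Let $\delta_if$ be the change in $f$ when $v_{ib}$ increases by one, and let $\delta=\delta_1\cdots\delta_n$. This operator involves the corners of a unit cube of profiles. For almost every $v$, the rules $x$ and $x^\mu$ agree at these corners and almost everywhere on each edge.

By the envelope formula, the lotteries along an edge in direction $v_{ib}$ determine the change in agent $i$'s payment. Writing $\Pi_\alpha=\sum_ip_i^\alpha$, balance therefore gives
$$\int\delta\Pi_\alpha(v)\,d\mu(\alpha)=0\qquad\text{for almost every }v. \tag{9}$$

If $\alpha_k=0$, then $\Pi_\alpha$ does not depend on $v_k$, so $\delta\Pi_\alpha=0$.

Now let $\alpha>0$ and $\kappa=\sum_i1/\alpha_i$. Consider the open set of profiles where every agent strictly prefers $o$ to each alternative outside $\{o,b\}$. Let $w=v^b-v^o$ and $z=\alpha\cdot w$. The operator $\delta$ annihilates affine functions and functions that omit some agent's report. So, away from ties,
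$$\delta\Pi_\alpha=\delta\Big[\Big(\sum_iw_i-\kappa z\Big)\mathbf 1[z>0]\Big].$$

Choose $v$ in this open set so that (9) holds at $v+te_b$ for almost every $t$, and take $T>\|w\|+1$. Then
$$\int_{-T}^Tt^{n-2}\,\delta\Pi_\alpha(v+te_b)\,dt=\delta\int_{-z}^Tt^{n-2}\Big(\sum_iw_i-\kappa z+(n-\kappa)t\Big)dt.$$
The upper limit contributes an affine function of $w$. The lower limit contributes
$$(-1)^n\Big[\frac{z^{n-1}\sum_iw_i}{n-1}-\frac{(n-\kappa)z^n}{n}-\frac{\kappa z^n}{n-1}\Big].$$
On a polynomial of degree $n$, the operator $\delta$ returns the coefficient of $w_1\cdots w_n$. This coefficient is $n!\prod_i\alpha_i$ for $z^n$, and $(n-1)!\,\kappa\prod_i\alpha_i$ for $z^{n-1}\sum_iw_i$. The terms in $\kappa$ cancel, leaving $(-1)^{n+1}n!\prod_i\alpha_i$.

Payments are bounded on bounded sets, uniformly in $\alpha$. So Fubini's theorem and (9) give $\int\prod_i\alpha_i\,d\mu=0$. ∎

## 6. Conclusion

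We showed that with more alternatives than agents, random pacing multipliers describe every truthful unanimous mechanism (Theorem 1). In that range, truthfulness in expectation gives nothing beyond lotteries over deterministic mechanisms, apart from ties. With fewer alternatives it gives more (Theorem 3), and for $m\ge3$ the additional mechanisms correspond exactly to admissible laws that are not probability measures (Theorem 2). We used the characterization to extend the necessity of sinks to randomized mechanisms (Theorem 4).

Two questions remain. What replaces Theorem 1 when unanimity is dropped? And which restricted domains, such as combinatorial auctions, admit a similar description?

## E-Companion: Missing Proofs

### EC.1. Proof of Lemma 3

We first record that
$$x_c(v-te_c)\to0\quad\text{as }t\to\infty. \tag{10}$$
Choose $a\ne c$ and $T>0$ with $x(v+Te_a)=e_a$. Apply Lemma 1(a) at $v+Te_a$, with every $h_i$ equal to $h=-Te_a-te_c$. This gives $t\,x_c(v-te_c)\le T$.

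For a nonempty set $B\subseteq A$, define its *spread* and, when $B\neq A$, its *lead*:
$$r_B=\max_{i,k\in N;\ a,b\in B}|(v_{ia}-v_{ib})-(v_{ka}-v_{kb})|,\qquad \ell_B=\min_{i\in N;\ b\in B;\ c\notin B}(v_{ib}-v_{ic}).$$

**Claim.** *For each $j<m$ there is $K_j\geq 1$ such that, if $|B|\le j$ and $\ell_B>K_jr_B$, then $x(v)$ is supported on $B$.*

We use induction on $j$. For $j=1$ the claim is unanimity. Let $|B|=j\ge2$, and set $K=K_{j-1}$, $L=(j-1)(K+1)$ and $r=r_B$. Fix $o\in B$. We use the following coordinates on profiles:

- the column $v^o$;
- $q_b=v_{1b}-v_{1o}$, for $b\in B\setminus\{o\}$;
- $y_{ib}=v_{ib}-v_{io}-q_b$, for $i\ge2$ and $b\in B\setminus\{o\}$;
- $z_{ic}=v_{ic}-v_{io}$, for $i\in N$ and $c\notin B$.

The spread $r$ is a norm of $y$. Let $\Omega$ be the open set of triples $(v^o,y,z)$ with every $z_{ic}<-Lr$.

**A wide gap isolates a smaller set.** Suppose $(v^o,y,z)\in\Omega$ and $\|q\|>Lr$. Sort $B$ by $q$, with $q_o=0$. Some consecutive gap exceeds $(K+1)r$. Let $B'$ be the set above the highest such gap.

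Every agent prefers each member of $B'$ to each member of $B\setminus B'$ by more than $Kr$. Moreover, each $a\in B'$ satisfies
$$q_a\ \ge\ \max_{b\in B}q_b-(j-2)(K+1)r\ \ge\ -(j-2)(K+1)r. \tag{11}$$
For $c\notin B$, it follows that $v_{ia}-v_{ic}\ge q_a-r-z_{ic}>Kr$. Thus $\ell_{B'}>Kr_{B'}$, which is an open condition. By induction, $x$ is supported on $B'$ throughout a neighborhood of the profile.

**The remaining probability vanishes.** Fix $c\notin B$, and define $E(v^o,y,z)=\int x_c\,dq$ on $\Omega$. The integrand vanishes for $\|q\|>Lr$, so
$$0\le E\le(2Lr)^{j-1}.$$
For $i\geq2$ and $b\in B\setminus\{o\}$, we have $\partial_{ib}=\partial/\partial y_{ib}$ and $D_b=\partial/\partial q_b$. Integrating the identity $\partial_{ib}D_cx_c=\partial_{ic}D_bx_c$ from (4) over $q$ gives $\partial_{y_{ib}}D_cE=0$ on $\Omega$.

For $t>0$, let $E_t$ be $E$ evaluated after lowering column $c$ by $t$. This operation stays in $\Omega$. Integrating the last identity along it shows that $E-E_t$ has zero gradient in $y$. The nonempty $y$-sections of $\Omega$ are convex neighborhoods of zero. So $E-E_t$ agrees almost everywhere with a function that does not depend on $y$.

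Since $|E-E_t|\le(2Lr)^{j-1}$ and $r\to0$ as $y\to0$, that function is zero. Let $t\to\infty$ through the integers. By (10) and dominated convergence, $E=0$ almost everywhere. By Lemma 1(c), $x_c=0$ at every profile with $(v^o,y,z)\in\Omega$. These profiles include all those with $\ell_B>Lr$, so we may take $K_j=L$. This proves the claim.

To finish, apply the wide-gap step to the profile $v+u$ with $B=A$ and $j=m$. There are now no coordinates $z$. We have $r\le4\|V\|$ and $q_b=u_b+V_{1b}$. Set $S=4L+1$.

If $\|u\|>S\|V\|$, then $\|q\|>Lr$, so $x$ is locally supported on a proper subset $B'$ of $A$. If $\max_bu_b>S\|V\|$, then $\max_bq_b>Lr$, and (11) shows that $o\notin B'$. ∎

### EC.2. Admissibility in Theorem 2

Suppose $\mu$ represents a truthful rule $x$. Take $\psi$ in (1) to be the density of a vector $G$ of independent standard Gumbel variables. The logit formula gives
$$\mathbb E\,x(v+G)=\langle\mu,\sigma(\alpha v)\rangle.$$
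The left side is a lottery, which gives the first part of (2). It is also an average of monotone maps of $v_i$. Hence its Jacobian in $v_i$,
$$J_i(v)=\big\langle\mu,\ \alpha_i\big(\operatorname{diag}\sigma(\alpha v)-\sigma(\alpha v)\sigma(\alpha v)^{\top}\big)\big\rangle,$$
is positive semidefinite. The second expression in (2) equals $2h^\top J_i(v)h$, so $\mu$ is admissible.

Conversely, let $\mu$ be admissible. For $\tau>0$, define $x^\tau(v)=\langle\mu,\sigma(\alpha v/\tau)\rangle$. By (2), this is a lottery, and its Jacobian in each $v_i$ is symmetric and positive semidefinite. So $x^\tau$ is the gradient of a convex function of $v_i$, and it is cyclically monotone in $v_i$.

By Tychonoff's theorem, these rules have a pointwise cluster point $x$ as $\tau\to0$. Cyclic monotonicity passes to $x$, and it is equivalent to truthfulness (Rochet 1987). If all agents strictly prefer $a$ to every other alternative, then $\sigma_a(\alpha v/\tau)\to1$ with all its derivatives, uniformly near $\Lambda$. Hence $x$ is unanimous.

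Finally, fix $v$. The maps $u\mapsto x^\tau(v+u)$ have Jacobians $\tau^{-1}\sum_iJ_i((v+u)/\tau)$. They are therefore gradients of uniformly Lipschitz convex functions, which we normalize to vanish at zero. As generalized functions, these gradients converge to the one defined by the right side of (1).

By the Arzelà–Ascoli theorem, the convex functions then converge locally uniformly. Their gradients converge wherever the limit is differentiable (Rockafellar 1970, Theorem 24.5), and so for almost every $u$. At each such $u$, the limit of the gradients equals $x(v+u)$. This proves (1). ∎
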